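\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{para}[equation]{}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
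\newcommand{\cV}{\mathcal V}
\newcommand{\tX}{\widetilde X}
\newcommand{\bt}{\mathbf t}
\newcommand{\pp}{\mathfrak p}
\newcommand{\zz}{\mathfrak z}
\newcommand{\hh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\sw}{\mathfrak{sw}}
\newcommand{\ct}{\chi_{\rm top}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\pol}{{\rm pol}}
\newcommand{\Ext}{{\rm Ex}}
\newcommand{\mean}[1]{\langle #1\rangle}

\title[The mean geometric genus]{The Seiberg--Witten invariant as the mean geometric genus of surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{normal surface singularities, rational homology spheres, geometric genus, Seiberg--Witten invariant, Poincar\'e series, lattice cohomology, Grothendieck ring}
\subjclass[2010]{Primary. 32S05, 32S25, 32S50, 57M27. Secondary. 14B07, 14J17}

\begin{abstract}
The Seiberg--Witten Invariant Conjecture predicted the geometric genus of a $\Q$--Gorenstein surface singularity from its rational homology sphere link. It is false in general, and on some resolution graphs no analytic type has the predicted genus. We prove that the predicted identity holds for every such link and every $spin^c$--structure, once the genus is replaced by its mean over the analytic types, taken with respect to the Euler characteristic. Likewise, the topological Poincar\'e series is the mean of the analytic one. In the Grothendieck ring, the mean of $\bL^{p_g}$ is the weighted cube count of lattice cohomology. The proofs rely on the space of pairs formed by an analytic type and a section of a natural line bundle.
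\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $(X,o)$ be a complex normal surface singularity whose link $M$ is a rational homology sphere, and fix a good resolution with dual graph $\Gamma$. Several analytic invariants of the germ have topological partners. The multivariable Poincar\'e series $\cP(\bt)$ of the divisorial filtration is paired with a series $\cZ(\bt)$ read from $\Gamma$. The geometric genus $p_g$ and its equivariant versions $p_{g,h}$, $h\in H_1(M,\Z)$, are paired with the normalized Seiberg--Witten invariants of $M$. For these pairs see e.g. \cite{CDG,CDGEq,NPS,NJEMS,NICM}.

N\'emethi and Nicolaescu \cite{NN1}, extending the Casson Invariant Conjecture of Neumann and Wahl \cite{NW}, predicted that $p_g$ equals its partner whenever $(X,o)$ is $\Q$--Gorenstein. This is the Seiberg--Witten Invariant Conjecture (SWIC); its equivariant form appears in \cite{NLine}. It holds for weighted homogeneous germs \cite{NN2}, for suspensions of irreducible plane curves \cite{NN3}, for splice quotients \cite{NO,BN}, and for Newton nondegenerate hypersurfaces \cite{Sig}. The stronger identity $\cP(\bt)=\cZ(\bt)$ holds for rational singularities \cite{CDG,CDGEq} and, more generally, for splice quotients \cite{NCL}.

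\begin{para}
Each of these results applies only to special graphs, and this restriction cannot be removed. Luengo-Velasco, Melle-Hern\'andez and N\'emethi \cite{LMN} disproved the SWIC by superisolated hypersurfaces, and they asked for the correct connections between the two sides. A better choice of the analytic type does not always help. In Example \ref{ex} the normalized Seiberg--Witten invariant is $7$, while every analytic type has $p_g\leq 5$. For the generic analytic type, $p_g$ and $\cP(\bt)$ were determined on all graphs by Nagy and N\'emethi \cite{NNII}, but in general the answers differ from the partners above. Nagy \cite{Nagy} proved that the possible values of $p_g$ form an interval.

Thus one is led to the following problem: \emph{find a relation between $p_g$ and the Seiberg--Witten invariant, and between $\cP(\bt)$ and $\cZ(\bt)$, which is valid for every graph.}
\end{para}

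\subsection{}
In this note we solve this problem by considering all the analytic types at once.

We fix the reduced exceptional curve $E=\cup_vE_v$, together with the line bundles $\cO_E(-E_v)$ and their maps to $\cO_E$. The analytic types with these data are built order by order along $E$, and at each order the choices form an affine space. Integration over these spaces with respect to the Euler characteristic associates with an analytic invariant $\varphi$ its \emph{mean} $\mean{\varphi}$. The mean involves no further choices, and the mean of a constant is that constant. Concretely, all these types occur in one family over an affine space $\Xi$, and
$$\mean{\varphi}=\sum_c c\cdot\ct(\{\xi\in\Xi\,:\,\varphi(X_\xi)=c\}).$$

For every rational homology sphere link, and for every choice of the data on $E$, we prove that
$$\mean{\cP(\bt)}=\cZ(\bt)=\prod_{v\in\cV}(1-\bt^{E_v^*})^{\kappa_v-2}$$
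(Theorem \ref{th:P}; the notations are explained in Section \ref{s:prel}). From this we deduce the equivariant SWIC in the mean (Theorem \ref{th:SW}):
$$\mean{p_{g,h}}=-\sw_{-h*\sigma_{can}}(M)-\frac{(K+2r_h)^2+|\cV|}{8}.$$
For an integral homology sphere this reads $\mean{p_g}=-\lambda(M)-(K^2+|\cV|)/8$, where $\lambda$ is the Casson invariant. The identity for the series has a version for arbitrary links as well. On the other hand, the formula for $p_g$ becomes false if the mean is taken only over the $\Q$--Gorenstein types, cf. Example \ref{ex}.

The mean can also be taken in the Grothendieck ring of varieties. Then it detects the weights of the cubes which generate lattice cohomology (Theorem \ref{th:mot}):
$$\mean{\bL^{p_g}}_{\rm mot}=\sum_{\square\subset R(E,Z)}(-1)^{\dim\square}\,\bL^{1-w(\square)}\qquad (Z\in-K+\cS',\ Z\geq E).$$
The same computation shows that the locus where $p_g$ exceeds its generic value by $i$ has codimension at least $i$. It also lists, in terms of $\Gamma$, the components for which equality holds (Corollary \ref{cor:strata}).

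The Euler characteristic is a signed measure. Hence the mean value formula gives no inequality for an individual germ, and it does not decide which germs satisfy the original SWIC.

\subsection{}
All the results come from Proposition \ref{prop:key}. On a fixed resolution, the extension of a section from $E$ to its neighbourhood is obstructed. If the analytic type is allowed to vary together with the section, then the obstructions disappear, and the pairs form a tower of affine bundles over the space of sections on $E$.

The closest earlier arguments are the following. The order by order construction of neighbourhoods is due to Grauert and Laufer \cite{Gr,La}. The idea of adapting the surface to a prescribed function goes back to Winters \cite{Wi}. In \cite{NNI,NNII} Nagy and N\'emethi study the spaces of effective Cartier divisors on a cycle. They change the gluing of the resolution in order to move the natural line bundles, and this determines the generic values of the invariants. Here we need a global description, which accounts for all the special strata too.

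\section{Preliminaries regarding the two sides of the conjecture}\label{s:prel}

\subsection{Notations}
Let $\tX\to X$ be a good resolution of a normal surface singularity. We regard $\tX$ as a germ along the exceptional curve $E$, whose components $\{E_v\}_{v\in\cV}$ are smooth. Let $\kappa_v$ be the valency of $v$ in $\Gamma$, and put $E_I=\sum_{v\in I}E_v$ for $I\subset\cV$.

The lattice $L=\oplus_v\Z E_v$ carries the negative definite intersection form. Its dual $L'\subset L\otimes\Q$ has the basis $\{E_v^*\}_v$ with $(E_v^*,E_w)=-\delta_{vw}$. We write $l'=\sum_vl'_vE_v$ and $\bt^{l'}=\prod_vt_v^{l'_v}$, and we order $L'$ coefficientwise. For $h\in H:=L'/L$, let $r_h$ be the representative with coefficients in $[0,1)$. Set $\cS'=\sum_v\Z_{\geq0}E_v^*$. All the coefficients of a nonzero element of $\cS'$ are positive, and for any $l'$ only finitely many $k\in\cS'$ satisfy $k\ngeq l'$. Finally, $K\in L'$ is the canonical class and $\chi(l')=-(l',l'+K)/2$.

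We write $\ct$ for the Euler characteristic with compact support of a constructible set. We use freely that the associated integral of constructible functions satisfies the Fubini theorem \cite{Vi}.

\subsection{Natural line bundles and their connections}\label{ss:nat}
If $M$ is a rational homology sphere, then ${\rm Pic}(\tX)$ and all the groups ${\rm Pic}(nE)$ are torsion free. For $l'\in L'$ the \emph{natural line bundle} $\cO(-l')$ is the unique line bundle with $\cO(-l')^{\otimes m}\simeq\cO_{\tX}(-ml')$, where $m>0$ and $ml'\in L$ \cite{NLine}. \emph{If $M$ is not a rational homology sphere, then throughout the paper $l'$ is restricted to $L$.}

There is a unique connection $\nabla$ on $\cO(-l')$, with logarithmic poles along $E$, which induces $d$ on $\cO_{\tX}(-ml')$. Near a smooth point of $E$, where $E=E_v=\{x=0\}$, take a frame $e$ with $e^m=x^{ml'_v}$. Then
\begin{equation}\label{eq:conn}
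\nabla e=l'_v\,\frac{dx}{x}\otimes e.
\end{equation}

For an effective cycle $Z\in L$, Riemann--Roch gives $\chi(\cO_Z(-l'))=\chi(l'+Z)-\chi(l')$. We will also use the Grauert--Riemenschneider vanishing theorem (see \cite{La72}):
\begin{equation}\label{eq:GR}
H^1(\tX,\cO(-l'))=0\quad\mbox{if }\ l'\in-K+\cS'.
\end{equation}

\subsection{The series $\cP(\bt)$ and $\cZ(\bt)$}
The analytic Poincar\'e series \cite{CDG,CDGEq,NPS} is $\cP(\bt)=\sum_{l'}\pp(l')\bt^{l'}$, where
$$\pp(l')=\sum_{I\subset\cV}(-1)^{|I|+1}\dim\frac{H^0(\tX,\cO(-l'))}{H^0(\tX,\cO(-l'-E_I))}.$$
A section of a line bundle on a cycle with support $E_I$ is \emph{regular} if its restriction to each $E_v$, $v\in I$, is not identically zero. The subscript `reg' denotes the subset of regular sections. Put
$$T(l')=H^0(\cO_E(-l')),\qquad A(l')={\rm im}\big(H^0(\tX,\cO(-l'))\to T(l')\big).$$
By inclusion--exclusion one has the first formula below, and we take the second as a definition:
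\begin{equation}\label{eq:pz}
\pp(l')=\ct(A(l')_\reg/\C^*),\qquad \zz(l'):=\ct(T(l')_\reg/\C^*).
\end{equation}
Both numbers vanish for $l'\notin\cS'$, and both equal $1$ for $l'=0$. Set $\cZ(\bt)=\sum_{l'}\zz(l')\bt^{l'}$. If $M$ is a rational homology sphere, then this is the usual topological series:
\begin{equation}\label{eq:Z}
\cZ(\bt)=\prod_{v\in\cV}(1-\bt^{E^*_v})^{\kappa_v-2}.
\end{equation}
For (\ref{eq:pz}) and (\ref{eq:Z}) see \cite{NICM} or \cite[\S 2]{NNcusp}. In \cite[\S 3]{NNcusp} the same definition of $\zz(l')$ is used for cusps.

\subsection{Equivariant genera and Seiberg--Witten invariants}
Assume that $M$ is a rational homology sphere. The equivariant genera are $p_{g,h}=h^1(\tX,\cO(-r_h))$, hence $p_{g,0}=p_g$. For $l'\geq r_h$ of class $h$, let $\hh(l')=\dim H^0(\cO(-r_h))/H^0(\cO(-l'))$ be the Hilbert function. Then
\begin{equation}\label{eq:hilb}
\sum_{l\in L,\ l\ngeq0}\pp(l'+l)=\hh(l')=\chi(l')-\chi(r_h)+p_{g,h}-h^1(\cO(-l')).
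\end{equation}
The first identity is proved in \cite{NCL}, see also \cite[\S 2.2]{NJEMS}. The second follows from the cohomology sequence of the inclusion $\cO(-l')\subset\cO(-r_h)$.

Let $\sigma_{can}$ be the canonical $spin^c$--structure of $M$, and denote the action of $H$ on $spin^c$--structures by $*$. With the sign convention of \cite{NJEMS}, the normalized Seiberg--Witten invariants are
$$\fs_h(M):=-\sw_{-h*\sigma_{can}}(M)-\frac{(K+2r_h)^2+|\cV|}{8}.$$
The equivariant SWIC is the identity $p_{g,h}=\fs_h(M)$. The topological counterpart of (\ref{eq:hilb}) is the following.

\begin{theorem}\label{th:JEMS}\cite[Theorem A]{NJEMS}
If $l'$ has class $h$ and all its $E^*_v$--coordinates are sufficiently large, then
$$\sum_{l\in L,\ l\ngeq0}\zz(l'+l)=\chi(l')-\chi(r_h)+\fs_h(M).$$
\end{theorem}

\section{The mean value of an analytic invariant}

In this section the link is arbitrary.

\subsection{Jets of a resolution}\label{ss:jets}
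We use a logarithmic form of the obstruction theory of \cite{Gr} and \cite[Ch. VI]{La}. For $n\geq1$ let $\cG_n$ be the sheaf on $E$ of germs of automorphisms $\alpha$ of $\tX$ with
$$\alpha^*f-f\in\cO(-nE),\qquad \alpha^*x_v/x_v-1\in\cO(-nE)$$
for all local functions $f$ and all local equations $x_v$ of the curves $E_v$. Where $E=\{xy=0\}$, respectively $E=\{x=0\}$, these are the maps
$$(x,y)\mapsto\big(x(1+x^ny^na),\,y(1+x^ny^nb)\big),\qquad (x,y)\mapsto\big(x(1+x^na),\,y+x^nb\big),$$
with $a,b$ holomorphic. We associate with them the vector fields $x^ny^n(ax\partial_x+by\partial_y)$ and $x^n(ax\partial_x+b\partial_y)$. This gives an isomorphism
$$\cG_n/\cG_{n+1}\simeq\Theta_n:=\Theta_{\tX}(-\log E)\otimes\cO_E(-nE).$$
The same formulae show that $\cG_1$ acts trivially on $\Theta_n$. In other words, $\cG_n/\cG_{n+1}$ is central in $\cG_1/\cG_{n+1}$.

\begin{definition}
Let $(\tX',E')$ be another resolution with graph $\Gamma$. An \emph{$n$--isomorphism} $\tX'\to\tX$ is an isomorphism $E'\to E$ preserving the labels $v$, together with local extensions to biholomorphisms of the surfaces. These extensions are taken modulo $\cG_n$, and they must agree modulo $\cG_n$ on the overlaps. The class of $\tX$ up to $n$--isomorphism is its \emph{$n$--jet}.
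\end{definition}

The $1$--jet amounts to the curve $E$ with the line bundles $\cO_E(-E_v)$ and their maps to $\cO_E$. The $n$--jet determines the space $nE$ and, by \ref{ss:nat}, the bundles $\cO_{nE}(-l')$. If $n$ is large in terms of $\Gamma$, then the $n$--jet determines the singularity \cite[Theorem 6.20]{La}.

Let $\Ext_n(\tX)$ be the set of pairs $(\tX',\psi)$, where $\psi:\tX'\to\tX$ is an $n$--isomorphism, up to $(n+1)$--isomorphisms compatible with $\psi$. The local liftings of $\psi$ to $(n+1)$--isomorphisms form a $\Theta_n$--torsor. Two pairs are equivalent exactly when their torsors are isomorphic. Hence we have an injection
\begin{equation}\label{eq:ext}
\Ext_n(\tX)\hookrightarrow H^1(E,\Theta_n).
\end{equation}
If $\tX$ is replaced by an $n$--isomorphic resolution, then this map changes by a translation.

\subsection{The family $\{\tX_\xi\}_\xi$}\label{ss:family}
For each $v$ choose a smooth point $p_v\in E_v$ of $E$. Choose coordinates $(x,y)$ on a bidisc around it, in which $E=\{x=0\}$ and $|y|<2$. We take the bidiscs disjoint, and we let $D$ be the union of the discs $\{y=0\}$. The divisor $D$ is ample on $E$. Therefore, for a vector bundle $\mathcal F$ on any $E_I$ one has $H^1(\mathcal F(*D))=0$, and the sequence
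\begin{equation}\label{eq:polar}
0\to H^0(\mathcal F)\to H^0(\mathcal F(*D))\xrightarrow{\ \pol\ }H^0(\mathcal F(*D)/\mathcal F)\to H^1(\mathcal F)\to0
\end{equation}
is exact. Here $*D$ allows poles of any order along $D$, and $\pol$ takes polar parts.

Consider collections of vector fields, one on each bidisc, of the form
$$x^n\big(a_v(y)\,x\partial_x+b_v(y)\,\partial_y\big),\qquad a_v,b_v\in y^{-1}\C[y^{-1}].$$
By (\ref{eq:polar}) there is a vector space $\Xi_n$ of such collections which maps isomorphically onto $H^1(E,\Theta_n)$. For $N\geq1$ set
$$\Xi=\Xi_1\oplus\cdots\oplus\Xi_{N-1}.$$
For $\xi=\sum_n\xi_n\in\Xi$ we write $\xi_{<n}=\xi_1+\cdots+\xi_{n-1}$.

The field $\xi$ vanishes along $E$. Hence its time--one flow $\exp(\xi)$ is defined near the annuli $\{x=0,\ 1/2<|y|<1\}$, where it is a section of $\cG_1$. Remove the sets $\{|y|\leq1/2\}$ from $\tX$ and glue back the sets $\{|y|<1\}$ by this flow. We choose its direction so that an outer function $f$ matches the inner function $\exp(\xi)f$. The result is a germ $\tX_\xi$ of a smooth surface along $E$, which is $1$--isomorphic to $\tX$. By Grauert's criterion \cite{Gr} it resolves a normal singularity $X_\xi$ with graph $\Gamma$.

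\begin{lemma}\label{lem:complete}
(a) The injection (\ref{eq:ext}) is bijective, hence $\Ext_n(\tX)$ is an affine space. For fixed $\xi_{<n}$, the class of $\tX_\xi$ in $\Ext_n(\tX_{\xi_{<n}})$ depends only on $\xi_n$, and it defines an affine isomorphism $\Xi_n\to\Ext_n(\tX_{\xi_{<n}})$.

(b) Every resolution with the same $1$--jet as $\tX$ is $N$--isomorphic to some $\tX_\xi$.
\end{lemma}

\begin{proof}
By centrality, $\exp(\xi)\equiv\exp(\xi_{<n})\exp(\xi_n)$ modulo $\cG_{n+1}$. Thus the identity maps of the pieces define an $n$--isomorphism $\tX_\xi\to\tX_{\xi_{<n}}$. Its class in $H^1(E,\Theta_n)$ is, up to sign, the class of $\xi_n$. This proves (a). Part (b) follows from (a) by choosing $\xi_1,\xi_2,\ldots$ successively.
\end{proof}

In particular, for large $N$ the family contains every analytic type with the given $1$--jet.

\subsection{The definition of the mean}
Let $\varphi$ be an integer valued invariant of the resolutions with graph $\Gamma$. We call it \emph{constructible} if it depends only on the $N$--jet for some $N$, and $\xi\mapsto\varphi(\tX_\xi)$ is a constructible function for each of the families above.

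\begin{definition}
The \emph{mean} of a constructible invariant is
$$\mean{\varphi}:=\int_\Xi\varphi(\tX_\xi)\,d\ct=\sum_{c\in\Z}c\cdot\ct(\{\xi\in\Xi:\varphi(\tX_\xi)=c\}).$$
The mean of a series is taken coefficientwise.
\end{definition}

The mean is linear, and $\mean{1}=1$.

\begin{lemma}
The mean depends only on $\varphi$ and on the $1$--jet of $\tX$.
\end{lemma}

\begin{proof}
For a function $\psi$ of $(n+1)$--jets, let $(M_n\psi)(\tX)$ be the integral of $\psi$ over $\Ext_n(\tX)$ with respect to $\ct$. By \ref{ss:jets} this is a function of $n$--jets, and its definition involves no choices. Integrate $\varphi$ successively over $\Xi_{N-1},\ldots,\Xi_1$. Each partial integral is constructible, and Lemma \ref{lem:complete}(a) gives
$$\mean{\varphi}=(M_1M_2\cdots M_{N-1}\varphi)(\tX).$$
Increasing $N$ has no effect, since an affine space has $\ct=1$.
\end{proof}

\subsection{Sections of natural line bundles in the family}\label{ss:sections}
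Put $\cL=\cO(-l')$. The flow $\alpha=\exp(\xi)$ lifts to $\cL$ by $e\mapsto(\alpha^*x/x)^{l'_v}e$. The power is well defined since $\alpha^*x/x=1$ on $E$. On sections this lift acts as $\exp(\nabla_\xi)$. Gluing by it, we obtain a line bundle $\cL_\xi$ on $\tX_\xi$ whose $m$--th power is $\cO_{\tX_\xi}(-ml')$. Hence $\cL_\xi$ is the natural line bundle $\cO_{\tX_\xi}(-l')$.

By (\ref{eq:conn}),
\begin{equation}\label{eq:act}
\nabla_{\xi_n}\big(x^jf(y)\,e\big)=x^{n+j}\big((j+l'_v)\,a_vf+b_vf'\big)\,e.
\end{equation}
Thus, on an effective cycle $Z$, the operators $\exp(\pm\nabla_\xi)$ are differential operators of finite order with poles along $D$. They depend polynomially on $\xi$.

A section of $\cL_\xi$ on $Z$ consists of an outer section $s$ and an inner section $s'$ with $s=\exp(-\nabla_\xi)s'$ on the annuli. This formula extends $s$ meromorphically across the discs. Consequently,
\begin{equation}\label{eq:sections}
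H^0(Z,\cL_\xi)=\{s\in H^0(Z,\cL(*D))\,:\,\exp(\nabla_\xi)s\mbox{ has no pole along }D\}.
\end{equation}
The pole orders of these sections $s$ are bounded independently of $\xi$. So (\ref{eq:sections}) is the kernel of a finite matrix whose entries are polynomials in $\xi$. By (\ref{eq:act}), if $Z\leq nE$ then this space depends only on $\xi_{<n}$. In particular, $T(l')$ is independent of $\xi$.

Now choose $Z\geq E$ with $l'+Z\in-K+\cS'$, and take $N$ with $Z\leq NE$. By (\ref{eq:GR}), for every analytic type one has
\begin{equation}\label{eq:trunc}
A(l')={\rm im}\big(H^0(\cO_Z(-l'))\to T(l')\big),\qquad h^1(\cO(-l'))=h^1(\cO_Z(-l')).
\end{equation}
It follows that $\pp(l')$ and $h^1(\cO(-l'))$ are constructible invariants. In the sequel $N$ is always so large that $Z\leq NE$ for the cycles $Z$ under discussion.

\section{The means of $\cP(\bt)$ and of the equivariant genera}

\subsection{The space of pairs (general $(X,o)$)}
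Let $Z$ be an effective cycle with support $E_I$, and let $\cL=\cO(-l')$. By \ref{ss:sections}, the set
$$\Sigma(Z,l'):=\{(\xi,s)\,:\,\xi\in\Xi,\ s\in H^0(Z,\cL_\xi)_\reg\}$$
is a quasi--affine variety. For $Z=0$ it is $\Xi$. By an \emph{affine bundle} we mean a Zariski locally trivial fibration whose fibre is a non--empty affine space.

\begin{proposition}\label{prop:key}
Assume that $l'_v\neq0$ for all $v\in I$. Then the restriction map
$$\rho:\Sigma(Z,l')\to H^0(\cO_{E_I}(-l'))_\reg$$
is a composition of affine bundles. Its relative dimension is $\dim\Xi+\chi(l'+Z)-\chi(l'+E_I)$.
\end{proposition}

\begin{proof}
Set $Z_n=\min(Z,nE)$, so that $Z_1=E_I$ and $Z_N=Z$. Write $Z_{n+1}=Z_n+E_{I_n}$. The kernel of $\cL|_{Z_{n+1}}\to\cL|_{Z_n}$ is the line bundle
$$\cM_n=\cO_{E_{I_n}}(-l'-Z_n)$$
on the reduced curve $E_{I_n}$. Let $\Sigma_n$ be the variety of pairs $(\xi_{<n},s)$ with $s\in H^0(Z_n,\cL_{\xi_{<n}})_\reg$. Then $\Sigma_N$ is the source of $\rho$ and $\Sigma_1$ is its target. We show that $\Sigma_{n+1}\to\Sigma_n$ is an affine bundle of rank $\dim\Xi_n+\chi(\cM_n)$. The sum of these ranks is the stated dimension.

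(a) First we write down the equations of a fibre. Fix $(\xi_{<n},s)\in\Sigma_n$ and put $s_1=s|_{E_I}$. Since $H^1(\cM_n(*D))=0$, the section $s$ has a lift $\tilde s\in H^0(Z_{n+1},\cL(*D))$, which we can choose linearly in $s$. The other lifts are $\tilde s+\sigma$, with $\sigma\in H^0(\cM_n(*D))$.

At the points $p_v$ with $v\notin I_n$, formula (\ref{eq:sections}) imposes no new condition. If $v\in I_n$, then $Z_{n+1}$ is given near $p_v$ by $x^{n+1}=0$. By (\ref{eq:act}) the operator $\nabla_{\xi_i}$ raises the order in $x$ by $i$. Hence, modulo $x^{n+1}$,
$$\exp(\nabla_{\xi_{<n}+\xi_n})(\tilde s+\sigma)=\exp(\nabla_{\xi_{<n}})\tilde s+\nabla_{\xi_n}s_1+\sigma.$$
The first term on the right has no pole modulo $x^n$. Thus its polar part $c$ belongs to the space $Q:=H^0(\cM_n(*D)/\cM_n)$. The fibre is the set of solutions $(\xi_n,\sigma)$ of the linear equation
\begin{equation}\label{eq:linear}
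\pol(\nabla_{\xi_n}s_1)+\pol(\sigma)=-c\qquad\mbox{in }Q.
\end{equation}

(b) Next we show that the left hand side is onto $Q$. Consider the morphism of sheaves
$$\mu:\Theta_n\to\cM_n,\qquad\theta\mapsto\nabla_\theta s_1.$$
To define it, lift $\theta$ locally to $\Theta_{\tX}(-\log E)(-nE)$ and $s_1$ to $\cL$. The derivative lies in $\cL(-nE)\subset\cL(-Z_n)$. A change of the lifts modifies it by a section of $\cL(-nE-E_I)\subset\cL(-Z_{n+1})$. So $\mu$ is well defined, and it is $\cO_E$--linear.

Near $p_v$, $v\in I_n$, formula (\ref{eq:conn}) gives
$$\mu(x^n\cdot x\partial_x)=l'_v\,x^ns_1.$$
This is not zero, because $l'_v\neq0$ and $s_1$ is regular. Therefore the cokernel of $\mu$ has finite support. As $E$ is a curve, $H^1(\mu):H^1(\Theta_n)\to H^1(\cM_n)$ is onto.

By (\ref{eq:polar}), the cokernel of $\sigma\mapsto\pol(\sigma)$ is $H^1(\cM_n)$. By the naturality of that sequence, the class of $\pol(\nabla_{\xi_n}s_1)$ in this cokernel is $H^1(\mu)([\xi_n])$. Since $\Xi_n$ maps onto $H^1(\Theta_n)$, the surjectivity follows.

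(c) By (b) and (\ref{eq:polar}), the solutions of (\ref{eq:linear}) form a non--empty affine space of dimension $\dim\Xi_n-h^1(\cM_n)+h^0(\cM_n)$. Choose $k$ with $H^1(\cM_n(kD))=0$, and so large that it bounds the pole orders of $c$ and $\nabla_{\xi_n}s_1$ for all points of $\Sigma_n$ and all $\xi_n$. Then $*D$ can be replaced by $kD$ in (\ref{eq:linear}). We obtain a finite linear system whose coefficients are regular functions on $\Sigma_n$, and whose linear part is onto at every point. Its solutions form an affine bundle.
\end{proof}

\subsection{The mean of $\cP(\bt)$ (general $(X,o)$)}
Let $A_\xi(l')\subset T(l')$ be the space $A(l')$ of the resolution $\tX_\xi$.

\begin{lemma}\label{lem:one}
Let $l'\in\cS'\setminus\{0\}$ and $s_1\in T(l')_\reg$. Then the constructible set
$$\Xi(s_1):=\{\xi\in\Xi\,:\,s_1\in A_\xi(l')\}$$
has Euler characteristic $1$.
\end{lemma}

\begin{proof}
Take $Z$ as in (\ref{eq:trunc}). All the coefficients of $l'$ are positive, so Proposition \ref{prop:key} applies, and $\ct(\rho^{-1}(s_1))=1$. By (\ref{eq:trunc}), the projection $\rho^{-1}(s_1)\to\Xi$ has image $\Xi(s_1)$. Its fibre over a point $\xi$ of the image is the affine space of all extensions of $s_1$ in $H^0(Z,\cL_\xi)$. Hence $\ct(\Xi(s_1))=1$.
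\end{proof}

\begin{theorem}\label{th:P}
For any good resolution of any normal surface singularity,
$$\mean{\cP(\bt)}=\cZ(\bt).$$
In particular, if the link is a rational homology sphere then, for every $1$--jet,
$$\mean{\cP(\bt)}=\prod_{v\in\cV}(1-\bt^{E_v^*})^{\kappa_v-2}.$$
\end{theorem}

\begin{proof}
It is enough to compare the coefficients at $l'\in\cS'\setminus\{0\}$. Consider
$$B=\{(\xi,[s_1])\in\Xi\times(T(l')_\reg/\C^*)\,:\,s_1\in A_\xi(l')\}.$$
This set is constructible, since it is the image of $\Sigma(Z,l')$ for $Z$ as in (\ref{eq:trunc}). The first projection and (\ref{eq:pz}) give $\ct(B)=\mean{\pp(l')}$. The second projection and Lemma \ref{lem:one} give $\ct(B)=\zz(l')$.
\end{proof}

\subsection{The Seiberg--Witten Invariant Conjecture in the mean}

\begin{theorem}\label{th:SW}
Assume that $M$ is a rational homology sphere. Then, for every $1$--jet and every $h\in H$,
$$\mean{p_{g,h}}=\fs_h(M)=-\sw_{-h*\sigma_{can}}(M)-\frac{(K+2r_h)^2+|\cV|}{8}.$$
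Moreover, $\mean{\hh(l')}=\sum_{l\in L,\,l\ngeq0}\zz(l'+l)$ for every $l'\geq r_h$ of class $h$.
\end{theorem}

\begin{proof}
In the sum (\ref{eq:hilb}) only the terms with $l'+l\in\cS'$ contribute. They are indexed by a finite set, which does not depend on the analytic type. Hence the second statement follows from Theorem \ref{th:P} by linearity.

Now let all the $E^*_v$--coordinates of $l'$ be large. By (\ref{eq:GR}) and (\ref{eq:hilb}),
$$\mean{\hh(l')}=\chi(l')-\chi(r_h)+\mean{p_{g,h}}.$$
The first statement follows by comparison with Theorem \ref{th:JEMS}.
\end{proof}

\begin{corollary}
Assume that $M$ is a rational homology sphere. If $p_{g,h}$ is constant on the analytic types with some fixed $1$--jet, then all of them satisfy $p_{g,h}=\fs_h(M)$. If $\cP(\bt)$ is constant on them, then it equals $\cZ(\bt)$.
\end{corollary}

\begin{remark}
By (\ref{eq:hilb}), the theorem also expresses $\mean{h^1(\cO(-l'))}$ in terms of $\cZ(\bt)$ for all $l'\geq r_h$. This can be compared with the virtual cohomology numbers of L\'aszl\'o and Nagy \cite{LN}, whose definition is modelled on splice quotients.
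\end{remark}

The next example shows that the mean cannot be replaced by the value at a well chosen analytic type, nor by a mean over the $\Q$--Gorenstein types.

\begin{example}\label{ex}
Let $\Gamma$ have a central vertex $v$ of weight $-20$ and three identical branches. Each branch consists of a $(-1)$--vertex, which is joined to $v$ and to two end vertices of weights $-2$ and $-3$. All the genera are zero. Blowing down the branches, we get a smooth surface $Y$ containing a rational curve $C$ with three ordinary cusps and $C^2=-2$. Thus $H=\Z/2$, and $2E_v^*$ is the total transform of $C$. Its multiplicities on each branch are $6,3,2$.

(a) We compute $\fs_0(M)$ by the surgery formula of \cite{BN}. Take the part of $\cZ(\bt)$ supported on $L$, and substitute $t_v=t$ and $t_w=1$ for $w\neq v$. Write the result as a polynomial $P^+(t)$ plus a rational function of negative degree. The formula says that $\fs_0(M)=P^+(1)+\sum_i\fs_0(M_i)$, where the $M_i$ are the links given by the components of $\Gamma\setminus v$. Here $M_i=S^3$ and $\fs_0(M_i)=0$.

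With $\tau=t^{1/2}$, the substitution turns the whole series (\ref{eq:Z}) into
$$\frac{(1-\tau+\tau^2)^3}{(1-\tau)^2}=1-\tau+3\tau^2+3\tau^4+\sum_{j\geq5}(j-2)\tau^j.$$
The part supported on $L$ is the even part, namely $3+3t+t^2+(4t-2)/(1-t)^2$. Hence
$$\mean{p_g}=\fs_0(M)=7.$$

(b) For every analytic type, $C$ is isomorphic to the tricuspidal plane quartic. The bundle $\cN=\cO_C(-C)$ has degree $2$. A subscheme of length $2$ lies on a unique line, so $h^1(\cN)=h^0(\cN)\leq1$. By duality, $h^1(\cN^2)\leq1$ and $h^1(\cN^j)=0$ for $j\geq3$. Therefore
$$p_g=h^1(\cO_{3C})\leq3+1+1=5.$$

(c) The canonical class of $Y$ is numerically $-3C$. Since ${\rm Pic}(Y)$ is torsion free, every $\Q$--Gorenstein type is Gorenstein. Such types exist by \cite{PP}. For them $\Omega^2_Y\simeq\cO_Y(-3C)$, hence $\omega_C\simeq\cN^2$. As ${\rm Pic}^0(C)=\C^3$, the bundle $\omega_C$ has a unique square root. It is cut out by the bitangent of the quartic, so $h^1(\cN)=1$ and $h^1(\cO_{2C})=4$. Applying duality on $3C$ and on $2C$, we find
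$$p_g=h^0(\cO_{3C})=1+h^0(\cO_{2C}(-C))=1+h^1(\cO_{2C})=5$$
for all the $\Q$--Gorenstein types.
\end{example}

\section{The mean in the Grothendieck ring}

In this section $M$ is a rational homology sphere, that is, $\Gamma$ is a tree of rational curves.

\subsection{Regular sections and weighted cubes}
Let $[W]$ be the class of a variety $W$ in the Grothendieck ring of complex varieties. We invert the class $\bL$ of the affine line.

A \emph{cube} is a pair $\square=(k,J)$ with $k\in L'$ and $J\subset\cV$. Its dimension is $|J|$, its vertices are the elements $k+E_{J'}$ with $J'\subset J$, and its weight is
$$w(k,J)=\max_{J'\subset J}\chi(k+E_{J'}).$$
These weighted cubes generate the complex of lattice cohomology \cite{NLat}. If $k_2-k_1\in L$ is effective, we write $\square\subset R(k_1,k_2)$ when all the vertices of $\square$ belong to $k_1+L$ and lie between $k_1$ and $k_2$.

\begin{lemma}\label{lem:cube}
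For any $k\in L'$ and $I\subset\cV$,
$$\bL^{-\chi(k+E_I)}\,[H^0(\cO_{E_I}(-k))_\reg]=\sum_{J\subset I}(-1)^{|J|}\,\bL^{-w(k,J)}.$$
\end{lemma}

\begin{proof}
Denote the left hand side by $G(k,I)$ and the right hand side by $F(k,I)$. For $I=\emptyset$ both equal $\bL^{-\chi(k)}$. As in \cite[\S 2.3]{NJEMS}, we proceed by removing end vertices. Choose $u\in I$ with at most one neighbour in $I$. Set $I'=I\setminus u$ and $d=-(k,E_u)$. For $J\subset I'$,
\begin{equation}\label{eq:leaf}
\chi(k+E_J+E_u)-\chi(k+E_J)=d+1-(E_J,E_u)\in\{d,d+1\}.
\end{equation}

If $d<0$, then $w(k,J\cup u)=w(k,J)$ for all such $J$, so $F(k,I)=0$. Also $G(k,I)=0$, since every section vanishes on $E_u$.

If $d\geq0$, then $w(k,J\cup u)=w(k+E_u,J)$, hence
$$F(k,I)=F(k,I')-F(k+E_u,I').$$
The bundle $\cO_{E_u}(-k-E_{I'})$ has degree at least $-1$. Thus the restriction $H^0(\cO_{E_I}(-k))\to H^0(\cO_{E_{I'}}(-k))$ is onto, and its kernel has dimension $\chi(k+E_I)-\chi(k+E_{I'})$. So the sections which are regular on $E_{I'}$ form a set of class $\bL^{\chi(k+E_I)}G(k,I')$. Those among them which vanish on $E_u$ form $H^0(\cO_{E_{I'}}(-k-E_u))_\reg$, whose class is $\bL^{\chi(k+E_I)}G(k+E_u,I')$. Therefore $G$ satisfies the same recursion as $F$.
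\end{proof}

\subsection{The motivic mean of $\bL^{p_g}$}
For a constructible invariant $\varphi$ set
$$\mean{\bL^\varphi}_{\rm mot}:=\bL^{-\dim\Xi}\sum_j\,[\{\xi\in\Xi:\varphi(\tX_\xi)=j\}]\cdot\bL^j.$$

\begin{theorem}\label{th:mot}
Assume that all the coefficients of $l'\in L'$ are positive. Then, for every effective cycle $Z$,
$$\mean{\bL^{h^1(\cO_Z(-l'))}}_{\rm mot}=\sum_{\square\subset R(l',\,l'+Z)}(-1)^{\dim\square}\,\bL^{\chi(l')-w(\square)}.$$
In particular, for every integral cycle $Z\geq E$ with $Z\in-K+\cS'$,
$$\mean{\bL^{p_g}}_{\rm mot}=\sum_{\square\subset R(E,Z)}(-1)^{\dim\square}\,\bL^{1-w(\square)}.$$
Thus these means depend only on $\Gamma$, and not on the $1$--jet or on the choices made in \ref{ss:family}.
\end{theorem}

\begin{proof}
Let $V$ be the variety of all pairs $(\xi,s)$ with $s\in H^0(Z,\cL_\xi)$, where $\cL=\cO(-l')$. Over the locus where $h^1=j$, it is a vector bundle of rank $j+\chi(l'+Z)-\chi(l')$. Hence
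$$[V]=\bL^{\dim\Xi+\chi(l'+Z)-\chi(l')}\cdot\mean{\bL^{h^1(\cO_Z(-l'))}}_{\rm mot}.$$

Since $\cO(-l_1)\cap\cO(-l_2)=\cO(-\max(l_1,l_2))$, for each $s$ there is a unique maximal cycle $0\leq l\leq Z$ with $s\in H^0(Z-l,\cL_\xi(-l))$. As an element of this space, $s$ is regular. Therefore
\begin{equation}\label{eq:strat}
V=\bigsqcup_{0\leq l\leq Z}\Sigma(Z-l,\,l'+l).
\end{equation}
Let $I(l)$ be the set of vertices in the support of $Z-l$. All the coefficients of $l'+l$ are positive. So Proposition \ref{prop:key} and Lemma \ref{lem:cube} give
$$[\Sigma(Z-l,l'+l)]=\bL^{\dim\Xi+\chi(l'+Z)}\sum_{J\subset I(l)}(-1)^{|J|}\,\bL^{-w(l'+l,J)}.$$
The cubes $(l'+l,J)$ with $0\leq l\leq Z$ and $J\subset I(l)$ are exactly the cubes of $R(l',l'+Z)$. This proves the first formula.

Finally, $H^0(\cO_E)=\C$ and $H^1(\cO_E)=0$. Together with (\ref{eq:GR}) this gives $p_g=h^1(\cO(-E))=h^1(\cO_{Z-E}(-E))$. Since $\chi(E)=1$, the second formula is the first one for $l'=E$ and the cycle $Z-E$.
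\end{proof}

\subsection{The strata of constant geometric genus}
Let $p_a=1-\min_{l\in L,\,l>0}\chi(l)$ be the arithmetic genus. Every analytic type satisfies $p_g\geq p_a$ \cite{Wa}. Let $\Xi^j\subset\Xi$ be the locally closed set where $p_g=j$. Recall that the maximal ideal cycle is the part supported on $E$ of the divisor of a generic element of the maximal ideal.

\begin{corollary}\label{cor:strata}
(a) Every irreducible component of $\Xi^{p_a+i}$ has codimension at least $i$ in $\Xi$.

(b) Consider, for all $i\geq0$ together, the components of $\Xi^{p_a+i}$ of codimension exactly $i$. They are in bijection with the cycles
$$k\in\cS'\cap L,\qquad k\neq0,\qquad\chi(k)=1-p_a.$$
A component corresponds to the maximal ideal cycle of its generic member.
\end{corollary}

\begin{proof}
Only finitely many cycles $k>0$ satisfy $\chi(k)=1-p_a$. Choose an integral cycle $Z\in-K+\cS'$ with $Z\geq k+E$ for all of them. Let $V$ be the variety of the previous proof, taken for $l'=E$ and the cycle $Z-E$. Over $\Xi^j$ it is a vector bundle of rank $j+\chi(Z)-1$. By (\ref{eq:strat}) it is also the disjoint union of the varieties $\Sigma(Z-k,k)$, $E\leq k\leq Z$.

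A line bundle on a forest of rational curves has a regular section if and only if all its degrees are non--negative, and in that case its $H^1$ vanishes. Hence, by Proposition \ref{prop:key}, each $\Sigma(Z-k,k)$ is either empty or irreducible of dimension
$$\dim\Xi+\chi(Z)-\chi(k)\ \leq\ d:=\dim\Xi+\chi(Z)-1+p_a.$$
Thus $\dim V\leq d$, which proves (a).

If $\chi(k)=1-p_a$, then $Z-k$ has full support. So the non--empty strata of dimension $d$ are exactly those indexed by the cycles listed in (b). Therefore both sets in (b) are in bijection with the $d$--dimensional components of $V$. By (\ref{eq:GR}), the maximal ideal $H^0(\cO_{\tX_\xi}(-E))$ maps onto the fibre of $V$ over $\xi$. At a generic point $(\xi,s)$ of the component indexed by $k$, the section $s$ is generic in its fibre, and its vanishing cycle is $k\leq Z-E$. Hence $k$ is the maximal ideal cycle of $\tX_\xi$.
\end{proof}

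\begin{remark}
Applied to the open stratum, part (a) shows that the generic value of $p_g$ is $p_a$. This is the formula of \cite[Theorem A(c)]{NNII}. The present argument shows that it holds inside every $1$--jet, hence also for special positions of the intersection points on the curves $E_v$.
\end{remark}

\end{document}
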